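\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand\Real{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand{\argmin}{\operatornamewithlimits{argmin}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\|#1\|_1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prope}{Property}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{method}[thm]{Method}

\title{Accelerated computation of channel capacities and John ellipsoids\\ with a unified analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Blahut--Arimoto algorithm finds the capacity of a channel with $n$ inputs to accuracy $\eps$ in $O(\eps^{-1}\log n)$ iterations. Its analogue for John ellipsoids and D-optimal designs has the same bound. We give one first-order method, with the same cost per iteration, which needs $O(\eps^{-1/2}\log(n/\eps))$ iterations for every classical or classical-quantum channel and for every set of $n$ points. The implied constant is absolute. Smoothness relative to the entropy is known to be insufficient for acceleration. We use instead that the partial derivatives of these objective functions are monotone and concave, and we obtain the accelerated rate for a whole class of such functions. The exponent $1/2$ is optimal among deterministic first-order methods which do not depend on the labeling of the variables.

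\medskip\noindent
\textbf{Keywords:} channel capacity, Blahut--Arimoto algorithm, John ellipsoid, D-optimal design, accelerated gradient method, Bregman distance, complexity theory.
\end{abstract}

\section{Introduction}

Multiplicative algorithms are standard tools for optimizing over probability vectors in information theory, statistics and convex geometry. Their iterations are cheap, and their worst-case guarantees depend on the instance only through the logarithm of its size. Two problems are the usual examples:
\begin{itemize}
\item {\it Channel capacity.} Maximize the mutual information, or the Holevo information, over the input distributions of a channel with $n$ inputs.
\item {\it John ellipsoid.} Find the smallest centered ellipsoid containing $n$ given points. The dual problem is D-optimal experimental design.
\end{itemize}
For the first problem, the bound of $O(\eps^{-1}\log n)$ iterations dates from 1972 \cite{Ari,Bla}. For the second, a bound of the same order is proved in \cite{CCLY}. In Euclidean smooth optimization, acceleration replaces $\eps^{-1}$ by $\eps^{-1/2}$. To our knowledge it has remained open whether this is possible for these two problems without paying a condition number or a power of the dimension.

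The general theory does not give such a result. The Blahut--Arimoto algorithm is a Bregman gradient method for a function which is smooth relative to the entropy \cite{HSF}. Relative smoothness does not permit acceleration in general \cite{DTdB}, and Aguirre and Ostrovskii \cite{AO26} recently showed that it does not do so for the entropy either. Hanzely, Richt\'arik and Xiao \cite{HRX} observed the rate $O(k^{-2})$ numerically for D-optimal design, but their estimate contains a factor which is known only after the run.

Our presentation parallels Ito's analysis \cite{Ito} of gradient-based methods by auxiliary functions, a development of Nesterov's estimate sequences \cite{Nes}. There, one inductive relation $(R_k)$ compares the objective value with an accumulated lower model, and the error term involves the objective function only at the generated points. This lets curvature be paid for step by step, even when the gradient is not Lipschitz continuous. We state our estimate in a similar form, with the entropy as the prox-function. In \cite{Ito} the error is finally bounded through a fixed norm. Here we show that the iterates themselves keep the relevant curvature small.

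The paper has three contributions.

First, we prove an accelerated rate, up to logarithms, for a class of convex functions on the nonnegative orthant whose partial derivatives are nondecreasing and concave (Theorem~\ref{main}). The rate holds for the objective value and also for the violation of the optimality conditions.

Second, we deduce that $O(\eps^{-1/2}\log(n/\eps))$ iterations suffice for classical and classical-quantum capacities (Theorem~\ref{thm-cap}) and for John ellipsoids (Theorem~\ref{thm-john}). In both cases the output passes the customary stopping test.

Finally, we show that $\Omega(\eps^{-1/2})$ iterations are necessary for both problems within a class of methods that contains the classical algorithms and ours (Theorem~\ref{thm-lower}).

Section~\ref{sec-setting} defines the problem class and reviews earlier methods. Section~\ref{sec-method} presents the method, and Section~\ref{sec-general} proves the general estimates. Section~\ref{sec-rates} applies them to the two problems and gives the lower bound.

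\section{Problem settings and earlier methods}\label{sec-setting}

\subsection{The problem class}

We write $x^{(j)}$ for the $j$-th coordinate of $x\in\Real^n$. Products, quotients, maxima, exponentials and inequalities of vectors are coordinatewise, and a scalar in such an expression stands for a constant vector. Logarithms are natural. We assume $n\ge2$ and denote the probability simplex of $\Real^n$ by $Q$.

Consider the problem
\[
f^*:=\min_{x\ge0}f(x),
\]
where $f:\Real^n_+\to\Real\cup\{+\infty\}$ is convex, is finite and twice continuously differentiable for $x>0$, and has a minimizer $x^*\ge 0$. For $y>0$ put
\[
g(y):=-\nabla f(y),\qquad l_f(y;x):=f(y)-\ip{g(y)}{x-y},\qquad \xi_f(y,x):=f(x)-l_f(y;x)\ge0 .
\]
The Bregman distance of the entropy is
\[
\xi(z,x):=\sum_{j=1}^n\Big(x^{(j)}\log\frac{x^{(j)}}{z^{(j)}}-x^{(j)}+z^{(j)}\Big)\ge0,\qquad z>0,\ x\ge0 .
\]

\begin{defi}
The class $\mathcal M$ consists of the functions $f$ as above such that, on the positive orthant and for every $j$,
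\begin{itemize}
\item[(M1)] $g^{(j)}(x)\ge g^{(j)}(y)$ whenever $x\le y$;
\item[(M2)] $g^{(j)}$ is convex;
\item[(M3)] $g^{(j)}((1-\tau)x)\le g^{(j)}(x)+3\tau$ whenever $g^{(j)}(x)\le1$ and $0\le\tau\le1/3$.
\end{itemize}
\end{defi}

Condition (M1) says that all entries of $\nabla^2f$ are nonnegative. Condition (M3) fixes the scale of $f$. The Hessian may be unbounded, and $x^*$ may have zero coordinates.

\subsection{Examples}\label{ssec-examples}

\noindent(i) {\it Channel capacity.}
A classical-quantum channel is a list of $m\times m$ density matrices $\rho_1,\dots,\rho_n$. Classical channels are the case of diagonal matrices. Put $\sigma(x):=\sum_jx^{(j)}\rho_j$. After restricting to the support of $\sum_j\rho_j$, this matrix is positive definite for $x>0$. With $D(\rho\|\sigma):=\tr\rho(\log\rho-\log\sigma)$, the capacity is
\[
\chi^*:=\max_{p\in Q}\chi(p),\qquad \chi(p):=\sum_jp^{(j)}\tr\rho_j\log\rho_j-\tr\sigma(p)\log\sigma(p).
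\]
The function $\chi$ is concave and takes values in $[0,\log n]$. We minimize the convex function
\[
f(x):=\tr\sigma(x)\log\sigma(x)-\sum_jx^{(j)}(1+\tr\rho_j\log\rho_j),
\]
for which $g^{(j)}(x)=D(\rho_j\|\sigma(x))$. For $s>0$, $p\in Q$ and $x>0$, direct substitution gives
\begin{equation}\label{cap-id}
f(sp)=s(\log s-1-\chi(p)),\qquad g(sx)=g(x)-\log s,\qquad \ip{\nabla f(x)}{x}=f(x)+\norm x .
\end{equation}
Thus $\min_{s>0}f(sp)=-e^{\chi(p)}$, attained at $s=e^{\chi(p)}$. Hence $f^*=-e^{\chi^*}$ and $\norm{x^*}=e^{\chi^*}$.

The logarithm is operator monotone and operator concave \cite[Chapter V]{Bha}, which gives (M1) and (M2). Condition (M3) follows from \eqref{cap-id}. So $f\in\mathcal M$.

For $p,p'\in Q$ with $p>0$ we also have
\begin{equation}\label{donald}
\ip{g(p)}{p'}=\chi(p')+D(\sigma(p')\|\sigma(p)).
\end{equation}
The last term is nonnegative, so $\chi(p)\le\chi^*\le\max_jg^{(j)}(p)$. The customary stopping test is therefore
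\begin{equation}\label{cap-test}
\max_jD(\rho_j\|\sigma(p))-\chi(p)\le\eps .
\end{equation}

\medskip\noindent(ii) {\it John ellipsoid and D-optimal design.}
Let nonzero vectors $v_1,\dots,v_n$ span $\Real^m$. Put
\[
M(x):=\sum_jx^{(j)}v_jv_j^T,\qquad \omega^{(j)}(x):=\frac1m\,v_j^TM(x)^{-1}v_j .
\]
Following \cite{Kha,CCLY}, the task is to find $p\in Q$ with
\begin{equation}\label{john-test}
\max_j\omega^{(j)}(p)\le1+\eps .
\end{equation}
Then $\{u:u^TM(p)^{-1}u\le(1+\eps)m\}$ contains all the points, and its volume is within a factor $(1+\eps)^{m/2}$ of the minimum. Also $(\det M(p))^{1/m}$ is within a factor $1+\eps$ of its maximum over $Q$.

We take $f(x):=\norm x-\frac1m\log\det M(x)$. This function is convex, lower semicontinuous and coercive, and
\begin{equation}\label{john-id}
g(x)=\omega(x)-1,\qquad \omega(sx)=\omega(x)/s,\qquad \ip{\nabla f(x)}{x}=\norm x-1 .
\end{equation}
Minimizing along a ray shows that $\norm{x^*}=1$. The function
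\[
1/\omega^{(j)}(x)=m\min\{u^TM(x)u:\ip{v_j}{u}=1\}
\]
is positive, concave and nondecreasing. Hence both $\omega^{(j)}$ and $\log\omega^{(j)}$ are convex and nonincreasing, which gives (M1) and (M2). If $g^{(j)}(x)\le1$ and $0\le\tau\le1/3$, then
\[
g^{(j)}((1-\tau)x)-g^{(j)}(x)=\frac{\tau}{1-\tau}\,\omega^{(j)}(x)\le3\tau .
\]
So $f\in\mathcal M$.

\subsection{Earlier methods}\label{ssec-earlier}

The classical algorithms start from the uniform vector $p_0\in Q$ and iterate
\begin{equation}\label{classical}
p_{i+1}:=p_i\,e^{g(p_i)}/Z_i\quad\text{in example (i)},\qquad\qquad p_{i+1}:=p_i\,\omega(p_i)\quad\text{in example (ii)},
\end{equation}
where $Z_i$ is the normalizing constant.

The first is due to Arimoto \cite{Ari} and Blahut \cite{Bla}, and to Nagaoka \cite{Nag} for classical-quantum channels. Its error after $k$ steps is $O(k^{-1}\log n)$; see also \cite{RISB,HSF}. The variants in \cite{Yu} improve its speed by factors which depend on the channel. The smoothing method of \cite{SSEL} has complexity of order $\eps^{-1}$.

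The second is the multiplicative algorithm of optimal design \cite{STT}. Cohen, Cousins, Lee and Yang \cite{CCLY} showed that its averaged iterate satisfies \eqref{john-test} after $O(\eps^{-1}\log(n/m))$ steps. Later work such as \cite{WY} lowers the cost of these steps.

A logarithmic dependence on $1/\eps$ is available from interior-point methods, with a number of Newton steps polynomial in the dimension. It is also available from local analyses such as \cite{AST}, with constants depending on the instance. These bounds are not comparable with the ones studied here.

For packing and covering linear programs, nonnegativity of the data is known to allow acceleration without a width parameter. Allen-Zhu and Orecchia \cite{AZO} achieve this with coordinate steps, and Diakonikolas and Kornowski \cite{DK} recently obtained a parallel method whose complexity is of order $\eps^{-1}$. From \cite{AZO} we borrow the idea of bounding second derivatives by first derivatives.

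\section{An accelerated method based on auxiliary functions}\label{sec-method}

\subsection{Parameters and auxiliary functions}

Given $K\ge1$, define
\[
\gamma:=\frac{2^{-17}}{K},\qquad t_k:=2^{10}K+\frac k4,\qquad \tau_k:=\frac1{t_k},\qquad \lambda_k:=\gamma t_k,\qquad A_k:=\gamma t_k^2,\qquad S_k:=\sum_{i=1}^k\lambda_i .
\]
We have not tried to optimize the constants. We shall use
\begin{equation}\label{param}
\lambda_k\tau_k=\gamma,\quad \tau_k=\frac{\lambda_k}{A_k}\le2^{-10},\quad \lambda_0=\sqrt{8\gamma K}=2^{-7},\quad A_0=8K,\quad A_k-\lambda_k\le A_{k-1}-\frac{\lambda_{k-1}}2 .
\end{equation}
The last inequality holds because $A_k-A_{k-1}=(\lambda_k+\lambda_{k-1})/4$ and $\lambda_{k-1}\le\lambda_k$.

Each iteration minimizes two auxiliary functions of the mirror-descent type:
\[
\psi_k(x):=2\lambda_kl_f(x_{k-1};x)+\xi(z_{k-1},x),\qquad \varphi_k(x):=\lambda_kl_f(x_k;x)+\xi(z_{k-1},x).
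\]

\subsection{The method}

\begin{method}\label{meth}
Choose $N\ge1$, $K\ge1$, a scalar $\delta>0$ and a point $x_0\ge\delta$.
\begin{itemize}
\item[(0)] Put $z_0:=x_0$.
\item[(1)] For $k=1,\dots,N$, compute
\begin{align*}
w_k&:=\argmin_{x\ge0}\psi_k(x)=z_{k-1}\exp(2\lambda_kg(x_{k-1})),\\
x_k&:=(1-\tau_k)x_{k-1}+\tau_kw_k,\\
z_k&:=\argmin_{x\ge\delta}\varphi_k(x)=\max\{\delta,\ z_{k-1}\exp(\lambda_kg(x_k))\}.
\end{align*}
\item[(2)] Return $\hat x_N:=S_N^{-1}\sum_{k=1}^N\lambda_kx_k$.
\end{itemize}
\end{method}

All generated points are positive. An iteration takes one evaluation of $g$ and $O(n)$ further operations.

The individual ingredients are known. The test points are running averages, as in the modified update of \cite[Method 3.1]{Ito} and in \cite{NS}. Reusing the previous gradient as a prediction is the optimistic step of \cite{RS}. Its combination with averaged test points gives acceleration under Lipschitz smoothness \cite{Cut,JRGS}. The floor $\delta$ is a device from online learning \cite{HW}. Taking $\tau_k$ near $4/k$ instead of $2/k$ makes the weighted errors summable, as in \cite{SBC}.

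\subsection{A property of the iterates}

Write
\[
a_k:=\lambda_kg(x_{k-1})\quad(k\ge1),\qquad c_k:=\lambda_kg(x_k)\quad(k\ge0),\qquad V:=\frac1{120}.
\]
The following property of the $k$-th iteration takes the place of a Lipschitz condition.

\begin{prope}\label{prop}
\leavevmode
\begin{itemize}
\item[(A1)] $c_k\le a_k+3\gamma$.
\item[(A2)] The point $b_k:=x_{k-1}-\frac12\tau_kw_k$ is positive, and $\lambda_kg(b_k)\le V$.
\end{itemize}
\end{prope}

By (A2), the vector $g$ is still small from above after half a step backwards along $w_k$. Convexity of $g$ then limits how fast it can decrease along $w_k$. The method does not check or enforce this property. We shall prove that it always holds.

\section{General convergence estimates}\label{sec-general}

This section is devoted to the proof of the following theorem.

\begin{thm}\label{main}
Let $f\in\mathcal M$, and let $x_0>0$ satisfy $g(x_0)\le0$. Suppose that
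\begin{equation}\label{hyp}
R\ge\max\{\norm{x_0},\ \norm{x^*},\ f(x_0)-f^*\},\qquad 0<\delta\le\frac{\min_jx_0^{(j)}}N,\qquad K\ge2\log\frac R\delta+6 .
\end{equation}
Put $\eta:=(2^{10}K/N)^2$. Then Method~\ref{meth} satisfies
\begin{align}
\max\{f(x_N),f(\hat x_N)\}-f^*&\le18R\eta,\label{est1}\\
g(\hat x_N)&\le\eta,\label{est2}\\
\frac1{S_N}\sum_{k=1}^N\lambda_k\ip{\nabla f(x_k)}{x_k}&\le18R\eta.\label{est3}
\end{align}
\end{thm}

The last two estimates are approximate forms of the optimality conditions $\nabla f(x)\ge0$ and $\ip{\nabla f(x)}x=0$.

\subsection{Strategy of the proof}

Let $F_k:=f(x_k)-f^*\ge0$, and let
\[
\Phi_k(x):=A_0F_0+\xi(x_0,x)+\sum_{i=1}^k\lambda_i\,[\,l_f(x_i;x)-f^*\,]
\]
be the accumulated model. Our counterpart of the relation in \cite[Section 4.1]{Ito} is
\[
(R_k)\qquad A_kF_k+\frac12\sum_{i=0}^{k-1}\lambda_iF_i+\xi(z_k,x)\le\Phi_k(x)+kn\delta+\sum_{i=1}^kE_i\qquad\text{for all }x\ge0 .
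\]
The error terms are
\[
E_k:=\sum_{j=1}^nz_{k-1}^{(j)}\,h(a_k^{(j)},c_k^{(j)})-(A_k-\lambda_k)\,\xi_f(x_k,x_{k-1}),\qquad h(a,c):=e^c-1-ce^{2a}.
\]

The relation $(R_k)$ needs only the convexity of $f$ (Lemma~\ref{lem-R}). The rest is an induction with three links:
\begin{itemize}
\item Property~\ref{prop} implies $E_k\le0$ (Lemma~\ref{lem-E}).
\item Upper bounds on $c_0,\dots,c_{k-1}$ imply Property~\ref{prop} at iteration $k$ (Lemma~\ref{lem-prop}).
\item If the errors are nonpositive, then $(R_k)$ bounds $z_k$, and this in turn bounds $c_k$ (Lemma~\ref{lem-c}).
\end{itemize}
The hypotheses of Theorem~\ref{main} are in force for the rest of the section.

\subsection{Validity of $(R_k)$}

\begin{lem}\label{lem-R}
The relation $(R_k)$ holds for $0\le k\le N$.
\end{lem}

\begin{proof}
The relation $(R_0)$ is an equality. Let $k\ge1$. Since $A_kx_k=(A_k-\lambda_k)x_{k-1}+\lambda_kw_k$ and $l_f(x_k;\cdot)$ is affine,
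\[
A_kf(x_k)=(A_k-\lambda_k)\,[f(x_{k-1})-\xi_f(x_k,x_{k-1})]+\lambda_kl_f(x_k;x)+\ip{c_k}{x-w_k}.
\]
The vector $\tilde z:=z_{k-1}e^{c_k}$ satisfies $\tilde z\le z_k\le\tilde z+\delta$. Hence, for $x\ge0$,
\[
\xi(z_k,x)\le\xi(\tilde z,x)+n\delta=\xi(z_{k-1},x)-\ip{c_k}x+\ip{z_{k-1}}{e^{c_k}-1}+n\delta .
\]
Add the two formulas, subtract $A_kf^*$, and use $w_k=z_{k-1}e^{2a_k}$. This gives
\[
A_kF_k+\xi(z_k,x)\le(A_k-\lambda_k)F_{k-1}+\xi(z_{k-1},x)+\lambda_k[l_f(x_k;x)-f^*]+n\delta+E_k .
\]
By the last inequality in \eqref{param} and $F_{k-1}\ge0$, the relation $(R_{k-1})$ now implies $(R_k)$.
\end{proof}

\subsection{The sign of the error term}

\begin{lem}\label{lem-E}
If Property~\ref{prop} holds at iteration $k$, then $E_k\le0$.
\end{lem}

\begin{proof}
Write $x:=x_{k-1}$, $x':=x_k$, $z:=z_{k-1}$, and omit the index $k$ from $a,b,c,w,\lambda,\tau$. For $s\ge0$ we have $(1+2s)x=2sb+(x+s\tau w)$. So (M2) and (A2) give $(1+2s)a\le2sV+\lambda g(x+s\tau w)$. Together with (M1), this shows that
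\begin{equation}\label{forward}
V-\lambda g(u)\le(1+2s)(V-a)\qquad\text{whenever }0<u\le x+s\tau w .
\end{equation}
Take $u=x'$ and $s=1$, and recall (A1). We obtain
\begin{equation}\label{sandwich}
3a-2V\le c\le a+3\gamma .
\end{equation}
Define
\[
\Delta:=c-a,\qquad J:=\{j:a^{(j)}\ge-2V\},\qquad \Theta:=\sum_{j\in J}w^{(j)}(\Delta^{(j)})^2 .
\]
By \eqref{sandwich}, we have $|\Delta^{(j)}|\le6V=1/20$ for $j\in J$.

\medskip\noindent{\it Step 1: $\sum_jz^{(j)}h(a^{(j)},c^{(j)})\le3\Theta$.}
In this step we fix $j$ and omit it from the notation. Note that
\begin{equation}\label{hint}
h(a,c)=c\Big(\int_0^1e^{sc}\,ds-e^{2a}\Big).
\end{equation}
If $j\notin J$, then \eqref{sandwich} gives $4a\le c\le0$. By Jensen's inequality the integral is at least $e^{c/2}\ge e^{2a}$, so $h(a,c)\le0$.

If $j\in J$ and $|\Delta|\le|a|$, then $c$ lies between $0$ and $2a$. For either sign of $a$, formula \eqref{hint} gives $h(a,c)\le0$.

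If $j\in J$ and $|\Delta|>|a|$, then $r:=c-2a$ satisfies $|r|\le2|\Delta|\le1/10$. Since $1\ge e^{2a}(1-2a)$,
\[
z\,h(a,c)\le ze^{2a}(e^r-1-r)\le\tfrac34wr^2\le3w\Delta^2 .
\]
Summing over $j$ completes Step 1.

\medskip\noindent{\it Step 2: $(A_k-\lambda)\,\xi_f(x',x)\ge3\Theta$.}
Define $\pi\in\Real^n$ by $\pi^{(j)}:=-5\tau w^{(j)}\Delta^{(j)}$ for $j\in J$, and $\pi^{(j)}:=0$ otherwise. Then $|\pi|\le\tau w/4$. Let $u$ be any point of the segment from $x$ to $x+\pi$, and let $H:=\nabla^2f(u)$. We have $u-\tau w/4\ge b>0$ and $u\le x+\tau w/4$.

The Jacobian of $g$ at $u$ is $-H$. Using (M2), then (M1) and (A2), and then \eqref{forward} with $s=1/4$, we get
\[
\frac\gamma4Hw\le\lambda g(u-\tau w/4)-\lambda g(u)\le V-\lambda g(u)\le\frac32(V-a).
\]
Thus $\gamma(Hw)^{(j)}\le18V=3/20$ for $j\in J$.

The matrix $H$ is symmetric with nonnegative entries, and
\[
2\pi^{(j)}\pi^{(l)}\le(\pi^{(j)})^2\frac{w^{(l)}}{w^{(j)}}+(\pi^{(l)})^2\frac{w^{(j)}}{w^{(l)}}
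\]
for all $j,l$. Therefore
\[
\pi^TH\pi\le\sum_{j\in J}\frac{(Hw)^{(j)}}{w^{(j)}}(\pi^{(j)})^2\le\frac3{20\gamma}\cdot25\tau^2\Theta=\frac{15}4\,\frac\tau\lambda\,\Theta .
\]
By Taylor's formula, $\xi_f(x,x+\pi)\le\frac{15}8\frac\tau\lambda\Theta$. Since $\nabla f(x)-\nabla f(x')=\Delta/\lambda$, it follows that
\[
0\le\xi_f(x',x+\pi)=\xi_f(x',x)+\xi_f(x,x+\pi)+\frac{\ip\Delta\pi}{\lambda}\le\xi_f(x',x)-\frac{25}8\,\frac\tau\lambda\,\Theta .
\]
Finally, $A_k-\lambda=(1-\tau)\lambda/\tau$ and $\frac{25}8(1-\tau)\ge3$. This completes Step 2, and the two steps give $E_k\le0$.
\end{proof}

\subsection{Validity of Property~\ref{prop}}

\begin{lem}\label{lem-prop}
Let $1\le k\le N$, and suppose that $c_i\le\lambda_0$ for $0\le i\le k-1$. Then Property~\ref{prop} holds at iteration $k$, and
\begin{equation}\label{slow}
c_i\le c_{i-1}+4\gamma,\qquad 1\le i\le k .
\end{equation}
\end{lem}

\begin{proof}
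Let $1\le i\le k$, and put $y_i:=(1-\tau_i)x_{i-1}$, so that $0<y_i\le x_i$. We have $g(x_{i-1})\le\lambda_0/\lambda_{i-1}\le1$. Hence (M1), (M3) and $\lambda_i-\lambda_{i-1}=\gamma/4$ give
\begin{equation}\label{chain}
c_i\le\lambda_ig(y_i)\le a_i+3\gamma,\qquad a_i=c_{i-1}+\frac\gamma4g(x_{i-1})\le c_{i-1}+\gamma .
\end{equation}
This proves (A1) and \eqref{slow}. It also shows that $\lambda_ig(y_i)\le\lambda_0+4\gamma$.

It remains to prove (A2). If $k=1$, then $g(x_0)\le0$ gives $w_1\le x_0$. So $b_1\ge y_1>0$, and $\lambda_1g(b_1)\le\lambda_0+4\gamma\le V$ by (M1).

Let $k\ge2$. From $z_{k-2}\ge\delta$ and $c_{k-1}\le\lambda_0$ we get $z_{k-1}\le e^{\lambda_0}z_{k-2}$. From \eqref{chain} we get $a_k\le c_{k-1}+\gamma\le a_{k-1}+4\gamma$. Therefore
\[
\frac{w_k}{w_{k-1}}=\frac{z_{k-1}}{z_{k-2}}\,e^{2(a_k-a_{k-1})}\le e^{\lambda_0+8\gamma}\le2 .
\]
Since $\tau_k\le\tau_{k-1}$, this implies $b_k\ge x_{k-1}-\tau_{k-1}w_{k-1}=y_{k-1}>0$. By (M1),
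\[
\lambda_kg(b_k)\le\frac{\lambda_k}{\lambda_{k-1}}(\lambda_0+4\gamma)\le(1+2^{-12})(2^{-7}+2^{-15})\le V .\qedhere
\]
\end{proof}

By \eqref{slow}, a coordinate of $c_k$ can be large only if it has been large for many iterations. During those iterations the same coordinate of $z$ grows exponentially from a value of at least $\delta$. The next lemma shows that $(R_k)$ rules this out.

\begin{lem}\label{lem-c}
Let $1\le k\le N$. Suppose that \eqref{slow} holds and that $E_1,\dots,E_k\le0$. Then
\begin{equation}\label{energy}
A_kF_k+\frac12\sum_{i=0}^{k-1}\lambda_iF_i+\xi(z_k,x^*)\le9KR,\qquad z_k\le\delta e^K,\qquad c_k\le\lambda_0 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{param} and \eqref{hyp},
\[
A_0F_0\le8KR,\qquad \xi(x_0,x^*)\le R\log(R/\delta)+R,\qquad kn\delta\le\norm{x_0}\le R .
\]
Since $l_f(x_i;x^*)\le f^*$ and $\log(R/\delta)+2\le K$, the relation $(R_k)$ at $x=x^*$ gives the first inequality.

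Next, $0\le\xi(z_k/2,x^*)=\xi(z_k,x^*)+\norm{x^*}\log2-\frac12\norm{z_k}$. Hence $\norm{z_k}\le20KR$. On the other hand, $e^{K/2}\ge e^3R/\delta$ and $e^{K/2}\ge K$, so $\delta e^K\ge20KR$. This proves the second inequality.

For the third, fix $j$ with $\theta:=c_k^{(j)}>0$. From $c_0\le0$ and \eqref{slow} we have $\theta\le4\gamma k$. So $r:=\lceil\theta/(4\gamma)\rceil$ is at most $k$. Using $z_i\ge z_{i-1}e^{c_i}$, $z_{k-r}\ge\delta$ and \eqref{slow}, we obtain
\[
K\ge\log\frac{z_k^{(j)}}{z_{k-r}^{(j)}}\ge\sum_{i=0}^{r-1}c_{k-i}^{(j)}\ge\sum_{i=0}^{r-1}(\theta-4\gamma i)\ge\frac{r\theta}2\ge\frac{\theta^2}{8\gamma}.
\]
Thus $\theta\le\sqrt{8\gamma K}=\lambda_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

We have $c_0\le0\le\lambda_0$. Let $1\le k\le N$, and suppose that $c_0,\dots,c_{k-1}\le\lambda_0$ and $E_1,\dots,E_{k-1}\le0$. Lemma~\ref{lem-prop} gives Property~\ref{prop} and \eqref{slow}. Then Lemma~\ref{lem-E} gives $E_k\le0$, and Lemma~\ref{lem-c} gives $c_k\le\lambda_0$. By induction, all errors are nonpositive and \eqref{energy} holds for $k=N$.

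Since $S_N\ge\gamma N^2/8$ and $A_N\ge\gamma N^2/16$, we have $K/S_N\le\eta$ and $K/A_N\le2\eta$. Put $\Sigma:=\sum_{k=1}^N\lambda_kF_k$. As $A_N\ge\lambda_N/2$, the left side of $(R_N)$ is at least $\Sigma/2$ for every $x\ge0$. In particular, \eqref{energy} yields $A_NF_N\le9KR$ and $\Sigma\le18KR$. These bounds and the convexity of $f$ prove \eqref{est1}.

By (M2),
\[
S_N\,g(\hat x_N)\le\sum_{k=1}^Nc_k\le\log\frac{z_N}{z_0}\le K,
\]
which proves \eqref{est2}. This use of convexity together with a telescoping sum follows \cite{CCLY}.

Finally, take $x=0$ in $(R_N)$. We have $l_f(x_k;0)-f^*=F_k-\ip{\nabla f(x_k)}{x_k}$ and $\xi(x_0,0)=\norm{x_0}$. Therefore
\[
\sum_{k=1}^N\lambda_k\ip{\nabla f(x_k)}{x_k}\le8KR+2R+\frac\Sigma2\le18KR,
\]
which proves \eqref{est3}.\qed

\section{Nearly optimal convergence rates for capacities and ellipsoids}\label{sec-rates}

We now apply Theorem~\ref{main} to the examples of Section~\ref{ssec-examples}. Table~\ref{table} compares the resulting numbers of evaluations of $g$ with those of the classical algorithms.

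\begin{table}[htbp]
\centering
\caption{Worst-case number of evaluations. The last column concerns the symmetric methods of Definition~\ref{def-sym}.}\label{table}
\smallskip
\begin{tabular}{|l|c|c|c|}
\hline
problem & classical algorithm & this paper & lower bound\\
\hline
channel capacity & $O(\eps^{-1}\log n)$ & $O(\eps^{-1/2}\log(n/\eps))$ & $\Omega(\eps^{-1/2})$\\
John ellipsoid & $O(\eps^{-1}\log(n/m))$ & $O(\eps^{-1/2}\log(n/\eps))$ & $\Omega(\eps^{-1/2})$\\
\hline
\end{tabular}
\end{table}

The procedure is the same for both problems. We run $T:=\lceil2\log n\rceil$ steps of \eqref{classical} and put $\bar p:=\frac1T\sum_{i=0}^{T-1}p_i$. Note that $\bar p\ge1/(nT)$. With a number $R$ specified below, we then run Method~\ref{meth} with
\begin{equation}\label{choice}
x_0:=R\,\bar p,\qquad \delta:=\frac R{nTN},\qquad K:=2\log(nTN)+6 .
\end{equation}
The output is $\hat p:=\hat x_N/\norm{\hat x_N}$.

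The choice \eqref{choice} meets the conditions on $\delta$ and $K$ in \eqref{hyp}. Given $\eps\in(0,1]$, we take the least $N$ for which $\eta=(2^{10}K/N)^2\le\eps/150$. Then $N=O(\eps^{-1/2}\log(n/\eps))$, with an absolute constant.

\subsection{Convergence rate for channel capacities}

\begin{thm}\label{thm-cap}
For every classical or classical-quantum channel with $n$ inputs and every $\eps\in(0,1]$, the procedure above with $R:=e^{\chi(\bar p)+1}$ returns $\hat p\in Q$ satisfying \eqref{cap-test}. In particular, $\chi^*-\chi(\hat p)\le\eps$. It uses $O(\eps^{-1/2}\log(n/\eps))$ evaluations of $g$.
\end{thm}

\begin{proof}
We first check the starting point by the classical argument. For every $j$,
\begin{equation}\label{BA}
\log Z_i=g^{(j)}(p_i)-\log\big(p_{i+1}^{(j)}/p_i^{(j)}\big).
\end{equation}
Average this with the weights $p_{i+1}$ and use \eqref{donald}. We get
\[
\log Z_i=\chi(p_{i+1})+D(\sigma(p_{i+1})\|\sigma(p_i))-\xi(p_i,p_{i+1})\le\chi(p_{i+1}).
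\]
The inequality holds because relative entropy does not increase under the channel $p\mapsto\sigma(p)$ \cite{Lin}. Summing \eqref{BA} over $i$ and using $0\le\chi\le\log n$ gives
\[
\sum_{i=0}^{T-1}g(p_i)\le\sum_{i=1}^T\chi(p_i)+\log n\le\sum_{i=0}^{T-1}\chi(p_i)+2\log n .
\]
By (M2) and the concavity of $\chi$, we conclude that $g(\bar p)\le\chi(\bar p)+1=\log R$. Hence $e^{\chi^*}\le R\le e^{\chi^*+1}$. By \eqref{cap-id} we have $g(x_0)\le0$ and $f(x_0)=0$. Thus $\norm{x_0}=R$ and $f(x_0)-f^*=\norm{x^*}=e^{\chi^*}\le R$. So Theorem~\ref{main} applies, and $18R\le49e^{\chi^*}$.

By \eqref{cap-id}, $\norm{x_k}\le\ip{\nabla f(x_k)}{x_k}+e^{\chi^*}$. Therefore \eqref{est3} gives $\norm{\hat x_N}\le e^{\chi^*}(1+49\eta)$, and \eqref{est2} gives
\[
g(\hat p)=g(\hat x_N)+\log\norm{\hat x_N}\le\chi^*+50\eta .
\]
By \eqref{est1}, $-e^{\chi(\hat p)}\le f(\hat x_N)\le-e^{\chi^*}(1-49\eta)$. Since $49\eta\le1/2$, this implies $\chi(\hat p)\ge\chi^*-98\eta$. The left side of \eqref{cap-test} is therefore at most $148\eta\le\eps$.
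\end{proof}

For a classical channel with transition matrix $W$, the total work is $O(\operatorname{nnz}(W)\,\eps^{-1/2}\log(n/\eps))$ operations, counting logarithms and exponentials as single operations. For a classical-quantum channel, each evaluation takes one matrix logarithm and $O(nm^2)$ further operations. The number of evaluations does not depend on $m$ or on the smallest transition probability.

\subsection{Convergence rate for John ellipsoids}

\begin{thm}\label{thm-john}
For every spanning set of $n$ nonzero vectors in $\Real^m$ and every $\eps\in(0,1]$, the procedure above with $R:=e$ returns $\hat p\in Q$ satisfying \eqref{john-test}. It uses $O(\eps^{-1/2}\log(n/\eps))$ evaluations of $\omega$, each costing $O(nm^2)$ operations.
\end{thm}

\begin{proof}
The starting point is checked as in \cite{CCLY}. The iterates of \eqref{classical} stay in $Q$, since $\ip{\omega(p)}p=1$. By the convexity of $\log\omega^{(j)}$,
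\[
\log\omega(\bar p)\le\frac1T\sum_{i=0}^{T-1}\log\omega(p_i)=\frac1T\log\frac{p_T}{p_0}\le\frac{\log n}T\le1 .
\]
Hence $g(x_0)\le0$ by \eqref{john-id}. It follows that
\[
f(x_0)-f^*\le\ip{\nabla f(x_0)}{x_0-x^*}\le\ip{\nabla f(x_0)}{x_0}=e-1 .
\]
Also $\norm{x_0}=e$ and $\norm{x^*}=1$, so Theorem~\ref{main} applies. By \eqref{john-id}, the estimates \eqref{est2} and \eqref{est3} give $\omega(\hat x_N)\le1+\eta$ and $\norm{\hat x_N}\le1+49\eta$. Therefore
\[
\omega(\hat p)=\norm{\hat x_N}\,\omega(\hat x_N)\le(1+49\eta)(1+\eta)\le1+\eps .\qedhere
\]
\end{proof}

\subsection{A lower bound for symmetric methods}

\begin{defi}\label{def-sym}
Consider a deterministic method which evaluates $g$ at $N$ positive points and returns a point of $Q$. We call it {\it symmetric} if each query, and the output, takes equal values at any two coordinates at which every earlier answer took equal values.
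\end{defi}

In particular, the first query is a constant vector. Every deterministic method which accesses the instance only through $g$ and commutes with permutations of the coordinates is symmetric. So are the algorithms \eqref{classical} and the procedure of this section. The following proof adapts the usual chain argument \cite{Nes} to the noisy typewriter channel.

\begin{thm}\label{thm-lower}
Let $N\ge1$ and $\eps_N:=1/(32(N+2)^2)$.
\begin{itemize}
\item[(i)] There is a classical channel with $2N+3$ inputs on which every symmetric method with $N$ evaluations returns $p$ with $\chi^*-\chi(p)\ge\eps_N$.
\item[(ii)] There are $4N+6$ vectors on which every symmetric method with $N$ evaluations returns $p$ such that $M(p)$ is singular or $\max_j\omega^{(j)}(p)\ge1+\eps_N$.
\end{itemize}
\end{thm}

\begin{proof}
(i) Let $n:=2N+3$ and $m:=n+1$. The outputs are $0,\dots,n$, and input $j$ is sent to $j-1$ or $j$ with probability $1/2$ each. An input vector $y$ produces the output vector $q$ with $q^{(i)}=(y^{(i)}+y^{(i+1)})/2$, where $y^{(0)}=y^{(n+1)}=0$. Then
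\[
g^{(j)}(y)=-\log2-\tfrac12\log\big(q^{(j-1)}q^{(j)}\big)
\]
is a fixed function of $y^{(j-1)},y^{(j)},y^{(j+1)}$. By induction, the $k$-th query is constant on $\{k,\dots,n+1-k\}$ and its answer is constant on $\{k+1,\dots,n-k\}$. Hence the returned point satisfies $p^{(N+1)}=p^{(N+2)}=:\alpha$.

From now on let $q$ be the output distribution of $p$, and let $u$ be the uniform distribution on the $m$ outputs. For $r<n$ we have $\sum_{i=0}^r(-1)^iq^{(i)}=(-1)^rp^{(r+1)}/2$. So the two sums $\sum_{i=0}^r(-1)^i(q^{(i)}-1/m)$ with $r\in\{N,N+1\}$ are $\alpha/2-1/m$ and $-\alpha/2$, in some order. One of them has modulus at least $1/(2m)$, and so $\norm{q-u}\ge1/(2m)$. By Pinsker's inequality, the relative entropies satisfy
\begin{equation}\label{pinsker}
\min\{D(q\|u),\,D(u\|q)\}\ge\tfrac12\norm{q-u}^2\ge\frac1{8m^2}=\eps_N .
\end{equation}
Now $\chi(p)=\log(m/2)-D(q\|u)$. The uniform distribution on the odd inputs has output distribution $u$, so $\chi^*=\log(m/2)$. This proves (i).

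(ii) Keep these values of $n$ and $m$, and let $\mathbf e_0,\dots,\mathbf e_n$ be the standard basis of $\Real^m$. Take the $2n$ vectors $(\mathbf e_{j-1}\pm\mathbf e_j)/\sqrt2$ for $1\le j\le n$. If both vectors of each pair $j$ have weight $y^{(j)}/2$, then $M$ is diagonal, and its diagonal is the vector $q$ produced by $y$ as above. Both vectors of pair $j$ then have the same value of $\omega$, namely
\[
\frac1{2m}\Big(\frac1{q^{(j-1)}}+\frac1{q^{(j)}}\Big).
\]
So a symmetric method always gives equal weights within each pair. The induction in (i) applies to the total weights of the pairs, and \eqref{pinsker} holds for the returned point. Suppose that $M(p)$ is nonsingular. Averaging over the $m/2$ odd values of $j$ and using Jensen's inequality shows that the largest coordinate of $\omega(p)$ is at least
\[
\frac1m\sum_{i=0}^n\frac1{mq^{(i)}}\ge e^{D(u\|q)}\ge1+\eps_N .\qedhere
\]
\end{proof}

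\section{Conclusion}

Channel capacities and John ellipsoids can be computed to accuracy $\eps$ in $O(\eps^{-1/2}\log(n/\eps))$ iterations, each as cheap as an iteration of the classical multiplicative algorithms. Both results come from one estimate for the class $\mathcal M$. In its proof the relation $(R_k)$ is used twice. It gives the convergence rate, as in \cite{Ito}, and it bounds the minimizers $z_k$, which controls the curvature met at the next iteration.

Several questions remain. Theorem~\ref{thm-lower} covers symmetric methods only, and we do not claim optimality among all first-order methods. Even for symmetric methods a logarithmic gap is left. Our constants are large, so a practical implementation would need an adaptive choice of $\gamma$. The analysis also assumes exact evaluations, and we have not combined it with the approximate leverage scores used in \cite{CCLY,WY}. Finally, the proof relies on the coordinatewise order, so it does not cover problems whose variable is a density matrix, such as the entanglement-assisted capacity.

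\end{document}
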